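\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\W{\mathcal{W}}
\def\LL{\mathcal{L}}
\def\e{\varepsilon}

\begin{document}
\title{\bf Reaction-diffusion equations in periodic media: flatness and convergence to pulsating fronts for general initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study periodic reaction-diffusion-advection equations of ignition or bistable type. In dimension two, every uniformly invading solution, whatever the shape of its initial support, is shown to be close to a pulsating front outside a set whose density decays like a power of the scale. No convexity of the front speed is assumed, and the solution need not have an asymptotic invasion shape. The same holds in every dimension when the slowness surface is strictly convex. The main step is a flatness theorem: if the arrival time is almost affine at a large scale, then the solution is almost a pulsating front at the unit scale. This also gives a Liouville theorem, and describes the limit profiles at every differentiability point of the invasion shape.
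\end{abstract}

\section{Introduction and main results}

The subject of this paper is the local shape, at large times, of the solutions $0\le u\le1$ of
\begin{equation}\label{eq}
\partial_tu=Lu+f(x,u),\qquad Lu:=\dv(A(x)\nabla u)+q(x)\cdot\nabla u,\qquad x\in\R^N,\ N\ge2.
\end{equation}
We keep the standing assumptions of Guo, Hamel and Rossi~\cite{GHR1}. All coefficients are $\Z^N$-periodic in $x$. The matrix $A\in C^{1,\alpha}$ is symmetric and positive definite. The drift $q\in C^1$ has zero divergence and zero mean. The functions $f$ and $\partial_sf$ belong to $C^{0,\alpha}(\R^N\times[0,1])$, and $f(\cdot,0)=f(\cdot,1)=0$.

It is proved in~\cite{GHR1} that pulsating fronts appear as limits of a solution along \emph{some} sequences of times and points. Whether the solution actually converges to fronts, especially for general initial data, is left open there and in the survey~\cite{R2}. We answer this question in the plane, and in higher dimensions under a convexity assumption.

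The results are stated in Sections~\ref{s11}-\ref{s12} and discussed in Section~\ref{s2}. Their proofs are in Section~\ref{s3}. Section~\ref{s4} contains the proofs of the auxiliary results.

\subsection{A main result for general initial conditions}\label{s11}

The following two hypotheses are in force in the whole paper.

\begin{hypothesis}\label{h1}
For some $\delta\in(0,1/2)$, all the functions $f(x,\cdot)$ are non-increasing in $[0,\delta]$ and in $[1-\delta,1]$.
\end{hypothesis}

\begin{hypothesis}\label{h2}
In each direction $e\in\mathbb S^{N-1}$, equation~\eqref{eq} has a pulsating front with a speed $c^*(e)>0$. This is an entire solution $U_e(x,x\cdot e-c^*(e)t)\in(0,1)$, with $U_e$ periodic in its first variable and $U_e(\cdot,-\infty)=1$, $U_e(\cdot,+\infty)=0$ uniformly.
\end{hypothesis}

We use two consequences from~\cite[Propositions~2.2-2.3]{GHR1}; see also~\cite{BH2,DR}. First, the speed is unique, and the front is unique up to time shifts and has a positive time derivative. If the front is normalized by the value $1/2$ at $(0,0)$, then $c^*(e)$ and $U_e\in L^\infty$ depend continuously on $e$. Second, there are $\theta\in(0,1)$ and $\rho>0$ such that
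\begin{equation}\label{inv}
u(0,\cdot)\ge\theta\text{ in }B_\rho\quad\Longrightarrow\quad u(t,\cdot)\to1\text{ locally uniformly as }t\to+\infty.
\end{equation}

Extend $c^*$ to $\R^N$ as a positively $1$-homogeneous function. The \emph{slowness surface} is
$$\Sigma:=\{p\in\R^N:c^*(p)=1\}=\{e/c^*(e):e\in\mathbb S^{N-1}\}.$$
For $p=e/c^*(e)$, let $\phi_p(t,x)$ be the normalized front in the direction $e$. It reaches the point $x$ at about the time $p\cdot x$, and $\phi_p(t+p\cdot k,x+k)=\phi_p(t,x)$ for $k\in\Z^N$. Some statements require one more assumption.

\begin{hypothesis}\label{h3}
Either $N=2$, or the set $\{c^*\le1\}$ is strictly convex.
\end{hypothesis}

\begin{definition}
The solution $u$ with a measurable initial datum $0\le u_0\le1$, $u_0\not\equiv0$, is \emph{uniformly invading} if $\inf_{\supp u_0}u(t,\cdot)\to1$ as $t\to+\infty$. A point $x$ is \emph{$\e$-planar} for $u$ if there are $p\in\Sigma$ and $t_0\in\R$ such that
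$$|u(t,y)-\phi_p(t-t_0,y)|\le\e\quad\text{for all }t>0\text{ and }y\in B_{1/\e}(x).$$
\end{definition}

Invading solutions with compactly supported data are uniformly invading. By~\eqref{inv}, so is the solution starting from the indicator function of any set $U$ whose points all lie within a bounded distance of a ball of radius $\rho+\sqrt N$ contained in $U$. The large-scale geometry of $U$ is arbitrary.

\begin{theorem}\label{th1}
Assume Hypothesis~\ref{h3} and let $u$ be uniformly invading. For every $\e>0$ there are $C,\gamma>0$ such that, in any cube of side $R\ge1$ disjoint from $\supp u_0$, the points which are not $\e$-planar can be covered by $CR^{N-\gamma}$ unit cubes.
\end{theorem}

\subsection{The flatness theorem and further main results}\label{s12}

Fix $K,C_0\ge1$, $\lambda>0$, and a continuous non-increasing function $\omega$ on $\R$ with $\omega(+\infty)=0$. For $R\in[0,+\infty]$, let $\F(R)$ be the class of pairs $(u,T)$ such that $u:(-R,+\infty)\times\R^N\to[0,1]$ solves~\eqref{eq}, $T:\R^N\to\R$ is $K$-Lipschitz, and
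\begin{equation}\label{class}
1-\omega(t-T(x))\le u(t,x)\le C_0\,e^{\lambda(t-T(x))}.
\end{equation}
We call $T$ an \emph{arrival time} of $u$. Every uniformly invading solution has one, by Proposition~\ref{pwidth} below. For $p\in\Sigma$, set
$$I(p):=\{\xi\in\R^N:\text{the segment }[p,\xi]\text{ is contained in }\Sigma\}.$$

\begin{theorem}\label{th2}
Let $R_n\to+\infty$ and $(u_n,T_n)\in\F(R_n)$, with $T_n(0)=0$. Assume that, for some $p\in\R^N$,
\begin{equation}\label{flat}
\sup_{|x|\le R_n}|T_n(x)-p\cdot x|=o(R_n).
\end{equation}
Then $p\in\Sigma$, and every locally uniform limit $v$ of a subsequence of $(u_n)$ has the following properties.
\begin{enumerate}
\item[(i)] If $N=2$, then $v$ is a time shift of $\phi_\xi$ for some $\xi\in I(p)$.
\item[(ii)] In any dimension, if $p$ does not belong to the tangent hyperplane of $\Sigma$ at any point other than $p$, then $v$ is a time shift of $\phi_p$.
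\end{enumerate}
\end{theorem}

The tangent hyperplanes exist by Proposition~\ref{pdiff}. The condition in (ii) holds for all $p\in\Sigma$ when $\{c^*\le1\}$ is strictly convex. The first consequence is a Liouville theorem.

\begin{corollary}\label{cor1}
Assume Hypothesis~\ref{h3}. Let $u$ be an entire solution which tends uniformly to $0$ as $t-T(x)\to-\infty$ and to $1$ as $t-T(x)\to+\infty$, for some Lipschitz function $T$. If $T(x)=p\cdot x+o(|x|)$ as $|x|\to+\infty$, then $p\in\Sigma$ and $u$ is a time shift of $\phi_p$.
\end{corollary}

For the second one, we recall some notions from~\cite{GHR1}. The set $\Omega(u)$ consists of the locally uniform limits of $u(t_n,x_n+\cdot)$ with $t_n\to+\infty$. Those for which $x_n/|x_n|\to e$ form $\Omega_e(u)$, and $\Omega(u)=\bigcup_e\Omega_e(u)$. A set $\W$ equal to the interior of its closure is the \emph{asymptotic invasion shape} of $u$ if $u(t,tx)$ tends to $1$ locally uniformly in $\W$, and to $0$ locally uniformly outside $\overline\W$. By~\cite{R1}, invading solutions with compactly supported data have the shape $\W_0=\{x:x\cdot\xi<1\text{ for all }\xi\in\Sigma\}$.

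\begin{corollary}\label{cor2}
Assume Hypothesis~\ref{h3}. Let $u$ be uniformly invading, with an asymptotic invasion shape $\W$. Let $\partial\W$ be differentiable at $z$, with outer unit normal $\nu$. Then $p:=\nu/(z\cdot\nu)\in\Sigma$ and
\begin{equation}\label{omega}
\Omega_{z/|z|}(u)\subset\big\{\phi_\xi(t,\cdot+y):\xi\in I(p),\ (t,y)\in\R\times\R^N\big\}\cup\{0,1\}.
\end{equation}
Equality holds if $I(p)=\{p\}$, and this is always the case when $u_0$ is compactly supported. In particular, if $u_0$ is compactly supported and $\partial\W_0$ is everywhere differentiable, then
$$\Omega(u)=\big\{\phi_\xi(t,\cdot+y):\xi\in\Sigma,\ (t,y)\in\R\times\R^N\big\}\cup\{0,1\}.$$
\end{corollary}

\section{Comments on the results, and two complementary propositions}\label{s2}

\subsection{The hypotheses and earlier work}

\paragraph{The hypotheses.} Hypotheses~\ref{h1}-\ref{h2} cover the usual ignition reactions~\cite{BH1}, and the bistable ones whose fronts advance in all directions. The set $\{c^*\le1\}$ need not be convex~\cite{DG,GR}, and the Huygens principle may then fail even at the leading order~\cite{GHR2}. In the plane, our results include all these media. The exceptional set in Theorem~\ref{th1} cannot be removed, because of the corners of $V$-shaped fronts~\cite{HMR,NT}.

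\paragraph{Earlier results.} Convergence to fronts is classical for homogeneous equations with compactly supported data (see e.g.~\cite{U}) and for periodic equations in dimension one (see e.g.~\cite{DHZ}). In higher-dimensional periodic media, the closest result is~\cite[Theorem~1.5]{GHR1}: at a point $z$ with interior and exterior tangent balls, $\Omega_{z/|z|}(u)$ \emph{contains} the profiles of $\phi_p$. Its authors conjecture equality at smooth points, and ask whether the last formula of Corollary~\ref{cor2} holds. Under Hypothesis~\ref{h3}, Corollary~\ref{cor2} answers the question. It also proves the conjecture for uniformly invading solutions, unless $p$ lies on a segment of $\Sigma$. In that case all the non-constant limit profiles are still pulsating fronts.

Berestycki and Hamel~\cite{BH2} proved a Liouville theorem for fronts staying at a \emph{bounded} distance from moving hyperplanes. Corollary~\ref{cor1} allows any sublinear error. For homogeneous equations, Wang~\cite{W} studied the blow-down limits of arrival times and proved the planarity of traveling waves with minimal speed. Theorem~\ref{th2} is an analogue, for moving fronts, of Savin's theorem on flat level sets~\cite{S}, with a different proof.

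\paragraph{What remains open.} We do not prove Theorem~\ref{th1} for $N\ge3$ without strict convexity. In that setting we only have Theorem~\ref{th2}(ii) and the two propositions below.

\subsection{Arrival times and differentiability of the speed}

\begin{proposition}\label{pwidth}
In any dimension, if $u$ is uniformly invading, then $(u,T)\in\F(0)$ for some $T$ and some $K,C_0,\lambda,\omega$. Moreover $T(x)\ge c\dist(x,\supp u_0)-C$ for some $c,C>0$.
\end{proposition}

Thus the transition from $0$ to $1$ takes a uniformly bounded time, even if~\eqref{eq} has intermediate stable states. In general non-periodic media, estimates of this kind hold in dimensions $N\le3$ for suitable reactions, by Zlato\v s~\cite{Z}.

\begin{proposition}\label{pdiff}
In any dimension, $c^*$ is differentiable in $\R^N\setminus\{0\}$. Let $\lambda>0$ be small. For $p\in\Sigma$ and $\tau\perp\nabla c^*(p)$, the equation
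\begin{equation}\label{lin}
\partial_tw=Lw+\partial_sf(x,\phi_p)\,w
\end{equation}
has an entire solution $w=w_\tau$ such that, for some $C$ and all $k\in\Z^N$,
\begin{equation}\label{corr}
|w|\le Ce^{\lambda(t-p\cdot x+|x|)},\qquad w(t+p\cdot k,x+k)=w(t,x)+(\tau\cdot k)\,\partial_t\phi_p(t,x).
\end{equation}
\end{proposition}

For strongly bistable equations without drift, the smoothness of $c^*$ is due to~\cite{G,GW}.

\subsection{Strategy of the proof of Theorem~\ref{th2}}

We compare the solution with its own lattice translates. This defines a convex set containing all the slopes seen at the unit scale. By the maximum principle, an extreme slope $\xi$ persists backward in time along a chain of macroscopic length, and flatness then forces $p$ to lie in the tangent hyperplane at $\xi$. The chains play the role of the backward characteristics of Dafermos~\cite{Da} and Evans~\cite{E}.

In the plane, the chain has two sides. On one of them the arrival time passes from the slope $\xi$ to the slope $p$ through a concave corner, and on the other through a convex one. As in Oleinik's chord condition, both corners can persist only if $[p,\xi]\subset\Sigma$. Finally, when all slopes lie in a segment of $\Sigma$, the problem is one-dimensional, and we conclude by touching the solution with all the fronts of that segment.

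\section{Proofs of the main results}\label{s3}

We start with three tools, proved in Section~\ref{s41}. Let $\Lambda:=\sup|\partial_sf|$. Translations in space are always by vectors of $\Z^N$, and limits are locally uniform, along subsequences.

\begin{lemma}\label{lmp}
Given $K\ge1$, there are $\lambda_0,C>0$ with the following property. Let $0<\lambda\le\lambda_0$, let $g$ be $(K+1)$-Lipschitz, let $E:=e^{\lambda(t-g(x))}$ and $\mu_0,\mu_1\ge0$. Let $w\in C^{1,2}((t_1,t_2]\times\R^N)$ grow at most exponentially, with initial trace $w(t_1,\cdot)\le\mu_1E(t_1,\cdot)$.
\begin{enumerate}
\item[(a)] If $\partial_tw\le Lw$ wherever $w>\mu_0E$, then $w\le C(\mu_0+\mu_1e^{-\lambda(t-t_1)/2})E$.
\item[(b)] If $\partial_tw\le Lw+\Lambda|w|$, then $w\le C\mu_1e^{\Lambda(t-t_1)}E$.
\end{enumerate}
\end{lemma}

When $w\le\mu_1E$ for all $t\le t_2$, we let $t_1\to-\infty$ in (a) and get $w\le C\mu_0E$.

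A point is called \emph{active} for a pair of functions $(v_1,v_2)$ if $v_1>v_2$, $v_1>\delta$ and $v_2<1-\delta$ there. Let $v_1$ be a subsolution and $v_2$ a supersolution, both with values in $[0,1]$. By Hypothesis~\ref{h1}, $w=v_1-v_2$ satisfies $\partial_tw\le Lw$ at every non-active point where $w>0$. So, to apply (a), it is enough to check that $w\le\mu_0E$ at the active points.

\begin{lemma}\label{lentire}
{\rm(a)} Let $T$ be Lipschitz, and let $u$ be an entire solution tending uniformly to $0$ and $1$ as $t-T(x)\to-\infty$ and $+\infty$. Then $(u,T)\in\F(\infty)$, with parameters depending only on the Lipschitz constant and on the rates of convergence.

{\rm(b)} If $(u,T),(v,T')\in\F(\infty)$ and $(u,v)$ has no active point, then $u\le v$.

{\rm(c)} If $(u,T)\in\F(\infty)$, then $\partial_tu>0$.
\end{lemma}

\begin{lemma}\label{ltouch}
Let $\zeta\in\R^N\setminus\Sigma$. There is $R_\zeta\ge1$ with the following property. Let $(u,T)\in\F(R)$, $T(x)\ge-R+R_\zeta$ and $F(y):=T(y)-\zeta\cdot y$. Then some $y\in B_{R_\zeta}(x)$ satisfies
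$$\begin{array}{lll}
F(y)\ge F(x)+1\ \text{ and }&\zeta\cdot y\le\zeta\cdot x,&\text{if }c^*(\zeta)>1,\\[2pt]
F(y)\le F(x)-1\ \text{ and }&T(y)\le T(x),&\text{if }c^*(\zeta)<1.
\end{array}$$
\end{lemma}

Since $u\le1$, in~\eqref{class} we may increase $K,C_0,\omega$ and decrease $\lambda$. We thus assume that $K\ge\max_\Sigma|p|$, that $\lambda$ is admissible in Lemma~\ref{lmp} and Proposition~\ref{pdiff}, and that $(\phi_p,p\cdot x)\in\F(\infty)$ for all $p\in\Sigma$. Fix $\kappa>0$ such that~\eqref{class} implies
$$u<\delta\ \text{ for }t\le T(x)-\kappa,\qquad u>1-\delta\ \text{ for }t\ge T(x)+\kappa.$$

\subsection{Proof of Theorem~\ref{th2}}

\subsubsection*{Level times and delays}

By parabolic estimates, a sequence in $\F(R_n)$ with $R_n\to+\infty$ and $T_n(0)$ bounded has a limit in $\F(\infty)$, and the time derivatives converge too. By Lemma~\ref{lentire}(c), if $(u,T)\in\F(R)$ and $T(x)+R$ exceeds some constant, then $u(\cdot,x)$ is increasing in $[T(x)-\kappa,T(x)+\kappa]$. For such $x$, and for each \emph{level} $s\in[\delta,1-\delta]$, there is a unique time $T_u(x,s)$ at which $u(\cdot,x)=s$. It lies within $\kappa$ of $T(x)$, and it is stable under the above limits.

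If $(t,y)$ is active for two such solutions $(u,v)$, some level $s$ lies strictly between $v(t,y)$ and $u(t,y)$. Since time derivatives are bounded,
\begin{equation}\label{active}
T_u(y,s)<t<T_v(y,s),\qquad(u-v)(t,y)\le C\big(T_v(y,s)-T_u(y,s)\big).
\end{equation}

For $k\in\Z^N$, define the \emph{delay} $S^u_k(x,s):=T_u(x+k,s)-T_u(x,s)$. Let $(v,T)\in\F(\infty)$. If $S^v_k\le\sigma$, then $v\le v(\cdot+\sigma,\cdot+k)$ by~\eqref{active} and Lemma~\ref{lentire}(b). The strong maximum principle gives
\begin{equation}\label{smp}
S^v_k\le\sigma,\text{ with equality somewhere}\quad\Longrightarrow\quad v\equiv v(\cdot+\sigma,\cdot+k)\text{ and }S_k^v\equiv\sigma.
\end{equation}
Furthermore,
\begin{equation}\label{front}
S^v_k\le\xi\cdot k\text{ for all }k\in\Z^N\quad\Longrightarrow\quad\xi\in\Sigma\text{ and $v$ is a time shift of }\phi_\xi.
\end{equation}
Indeed, using $\pm k$ one finds $S_k^v\equiv\xi\cdot k$. Hence $T(x)-\xi\cdot x$ is bounded, and $\xi\in\Sigma$ by Lemma~\ref{ltouch}. By~\eqref{smp}, $v$ is a pulsating front, and uniqueness applies.

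\subsubsection*{The extreme slopes}

Let $(u_n,T_n)$ be as in Theorem~\ref{th2}. If $p\notin\Sigma$, apply Lemma~\ref{ltouch} with $\zeta=p$ repeatedly, $\lfloor R_n/(2KR_p)\rfloor$ times, starting from $0$. This contradicts~\eqref{flat}. Hence $p\in\Sigma$.

For $k\in\Z^N$, set
$$M(k):=\lim_{r\to0^+}\ \limsup_{n\to+\infty}\ \sup\big\{S_k^{u_n}(x,s):|x|\le rR_n,\ s\in[\delta,1-\delta]\big\}.$$
Let $\LL$ be the set of limits of $u_n(t_n+\cdot,l_n+\cdot)$ with $l_n=o(R_n)$ and $t_n-T_n(l_n)$ bounded. Every $v\in\LL$ satisfies $S^v_k\le M(k)$. Let $\LL_k:=\{v\in\LL:S^v_k\equiv M(k)\}$. By~\eqref{smp}, if $x_n=o(R_n)$ and $S_k^{u_n}(x_n,s_n)\to M(k)$ along a subsequence, then the limits around $(T_n(x_n),x_n)$ belong to $\LL_k$. In particular $\LL_k\ne\emptyset$.

The function $M$ is subadditive and $|M(k)|\le K|k|+2\kappa$. Since $\LL_k\ne\emptyset$, one has $M(jk)=jM(k)$ for integers $j\ge1$. So $M$ extends to a convex, positively $1$-homogeneous function on $\R^N$. We call \emph{extreme slope} the gradient $\xi=\nabla M(y)$ at any point $y\ne0$ of differentiability. These points are dense, and $M(y)=\xi\cdot y$ there. Therefore, if a compact set $I$ contains all the extreme slopes, every $v\in\LL$ satisfies
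\begin{equation}\label{hull}
S_k^v\le h_I(k):=\max_{\xi\in I}\xi\cdot k\qquad\text{for all }k\in\Z^N.
\end{equation}
The theorem rests on the next two lemmata.

\begin{lemma}\label{lslope}
Every extreme slope $\xi$ belongs to $\Sigma$ and satisfies $\nabla c^*(\xi)\cdot p=1$. If $N=2$, then $[p,\xi]\subset\Sigma$.
\end{lemma}

\begin{lemma}\label{lsegment}
Let $N=2$ and let $I\subset\Sigma$ be a compact segment, possibly a point. If $(v,T)\in\F(\infty)$ satisfies~\eqref{hull}, then $v$ is a time shift of $\phi_\xi$ for some $\xi\in I$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th2}]
The limit $v$ belongs to $\LL$. If $N=2$, the set $I(p)$ lies in the tangent line at $p$, so it is a compact segment. It contains the extreme slopes by Lemma~\ref{lslope}, and Lemma~\ref{lsegment} gives~(i). In case~(ii), the tangent hyperplane at $\xi$ being $\{y:\nabla c^*(\xi)\cdot y=1\}$, the only extreme slope is $p$. Then~\eqref{hull} and~\eqref{front} conclude.
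\end{proof}

\subsection{Backward chains}

We say that $u$ is \emph{$\e$-close} to $\phi$ if $|u-\phi|\le\e$ in $\{|t|+|x|<1/\e\}$. The first lemma provides one step of the chain.

\begin{lemma}\label{lstep}
Let $\xi\in\Sigma$ and $\tau\perp\nabla c^*(\xi)$. There is $C_1>0$ such that, for every $J\ge1$, the following holds with some $\e\in(0,1)$. Let $R\ge1/\e$ and $R^{-2}\le\mu\le\e$. Let $(u,T),(v,T')\in\F(R)$, with $u$ and $v$ both $\e$-close to $\phi_\xi$. Assume that $T_u(x,s)=T_v(x,s)=:t_0$ for some $x\in[0,1]^N$ and some level $s$. Then there are $y\in B_{R/(2K)}$ and a level $s'$ such that $T_u(y,s')\le t_0-J$ and
\begin{equation}\label{step}
T_v(y,s')-T_u(y,s')\ge\mu\big(\tau\cdot(y-x)+\e e^{\lambda|y-x|}-C_1\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi=\phi_\xi$, and let $w_\tau$ be given by Proposition~\ref{pdiff}. By~\eqref{corr}, there is $C'$ such that
$$\Big|\frac{w_\tau}{\partial_t\phi}(t,y)-\tau\cdot(y-x)\Big|\le C'\quad\text{whenever }\delta\le\phi(t,y)\le1-\delta\text{ and }x\in[0,1]^N.$$
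Set $C_1:=2C'+1$ and $w_*:=w_\tau-(C'+1)\partial_t\phi$. Suppose that, for some $J$, there are counterexamples with $\e\to0$. We omit their index. Then $u,v\to\phi$, and we may assume that $(t_0,x)\to(\bar t,\bar x)$. Note that $\phi(\bar t,\bar x)\in[\delta,1-\delta]$, whence $w_*(\bar t,\bar x)<0$.

Let $w:=(u-v)/\mu$ and $E:=e^{\lambda(t-T(y)+|y|)}$. By~\eqref{class}, $w\le C_0R^2e^{-\lambda|y|}E$ everywhere. In particular $w\le E$ for $|y|\ge R/(2K)$. At an active point with $t\le t_0-J$ and $|y|<R/(2K)$, the failure of~\eqref{step} and~\eqref{active} give $w\le Ce^{\lambda|y|}\le CE$. Lemma~\ref{lmp}(a), with $t_1=1-R$, yields $w\le CE$ for $-R/2\le t\le t_0-J$. By Lemma~\ref{lmp}(b), such a bound persists up to the time $t_0+1$.

The function $w$ solves $\partial_tw=Lw+aw$, where $|a|\le\Lambda$ and $a\to\partial_sf(y,\phi)$ locally uniformly. It is locally bounded above, and $w(t_0,x)=0$. By the Harnack inequality, it is locally bounded in $\{t<\bar t\}$. It therefore converges there to a solution $W\le Ce^{\lambda(t-\xi\cdot y+|y|)}$ of the equation linearized around $\phi$.

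Take $(t,y)$ with $t<\bar t-J$ and $\delta<\phi(t,y)<1-\delta$, and let $s':=u(t,y)$. Then $T_u(y,s')=t$ and $T_v(y,s')\to t$, so that
$$(u-v)(t,y)=\big(T_v(y,s')-T_u(y,s')\big)\big(\partial_t\phi(t,y)+o(1)\big).$$
Since~\eqref{step} fails, we get $W\le(\tau\cdot(y-\bar x)-C_1)\partial_t\phi\le w_*$ at such points. At all other points $\partial_sf(y,\phi)\le0$. Lemma~\ref{lmp}(a), with $\mu_0=0$, then gives $W\le w_*$ for $t\le\bar t-J$.

Finally, let $\tilde w$ solve $\partial_t\tilde w=L\tilde w+a\tilde w$ with the datum $\max(w,w_*)$ at time $\bar t-J$. These data have a uniform exponential bound and converge locally uniformly to $w_*$. Hence $\tilde w\to w_*$ locally uniformly. We obtain $0=w(t_0,x)\le\tilde w(t_0,x)\to w_*(\bar t,\bar x)<0$, a contradiction.
\end{proof}

\begin{lemma}\label{lchain}
Let $\xi$ be an extreme slope. Then $\xi\in\Sigma$. Let $\tau\perp\nabla c^*(\xi)$ and $C_1$ be as in Lemma~\ref{lstep}, and let $J\ge1$. There is $C_J$ such that, for each $H\ge2$, there is $\sigma\in(0,1/H]$ with the following property. For infinitely many $n$, there are points $x_0,\dots,x_m\in B_{R_n/H}$, with $m=\lfloor\sigma R_n\rfloor$ and $d_i:=|x_{i+1}-x_i|$, such that, for all $i$,
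\begin{gather}
T_n(x_{i+1})\le T_n(x_i)-J,\label{c1}\\
|T_n(y)-T_n(x_i)-\xi\cdot(y-x_i)|\le4\kappa\quad\text{for }|y-x_i|\le H^2,\label{c2}\\
\textstyle\sum_je^{\lambda d_j}\le C_Jm,\qquad\tau\cdot(x_m-x_0)\le(C_1+2)m,\label{c3}\\
|T_n(x_i)-T_n(x_0)-\xi\cdot(x_i-x_0)|+|(\xi-p)\cdot(x_i-x_0)|\le C_Jm/H.\label{c4}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: an almost maximal delay identifies the front.} Let $\xi=\nabla M(y_0)$, and choose $k_i\in\Z^N$ with $k_i/|k_i|\to y_0/|y_0|$. If $v\in\LL_{k_i}$ and $l\in\Z^N$, then
$$S^v_l=S^v_{jk_i+l}-jM(k_i)\le M(jk_i+l)-M(jk_i)\qquad\text{for all }j\ge1.$$
As $j\to+\infty$, the right-hand side tends to the one-sided derivative of $M$ at $k_i$ in the direction $l$. By convexity and homogeneity, the latter tends to $\xi\cdot l$ as $i\to+\infty$. By~\eqref{front}, $\xi\in\Sigma$, and every sequence $v_i\in\LL_{k_i}$ with $v_i(0,0)=1/2$ converges to $\phi_\xi$.

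Let $\e$ be given by Lemma~\ref{lstep} with $J+2\kappa$ in place of $J$. Choose $\e'\le\e$, depending on $H$, so small that any $(u,T)$ in our class with $u$ $\e'$-close to $\phi_\xi$ satisfies $|T(y)-\xi\cdot y|\le2\kappa$ for $|y|\le H^2+\sqrt N$. Fix $k$ such that all $v\in\LL_k$ with $v(0,0)=1/2$ are $\e'/2$-close to $\phi_\xi$. Write $S:=S_k^{u_n}$.

There is $\eta>0$ such that, if $n\ge1/\eta$, $|x|\le\eta R_n$ and $S(x,s)\ge M(k)-\eta$, then both
$$u_n(t_*+\cdot,l+\cdot)\quad\text{and}\quad u_n(t_*+S(x,s)+\cdot,l+k+\cdot)$$
are $\e'$-close to $\phi_\xi$. Here $l\in\Z^N$, $x-l\in[0,1)^N$ and $t_*:=T_{u_n}(l,1/2)$. Indeed, along counterexamples with $\eta\to0$, the two functions would converge to the same normalized element of $\LL_k$.

\emph{Step 2: iteration.} Choose $C'$, independent of $H$, such that
$$P(h):=\tau\cdot h+\e e^{\lambda|h|}-C_1\ge\tfrac\e2e^{\lambda|h|}-C'\qquad\text{for all }h\in\R^N.$$
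Set $\eta':=\eta/(C'+1)$. Take $r<\min(\eta,1/H,1/(8K))$ such that $S\le M(k)+\eta'$ in $B_{2rR_n}$ for large $n$. For infinitely many $n$ there is $(x_0,s_0)$ with $|x_0|\le rR_n/2$ and $S(x_0,s_0)\ge M(k)-\eta'$. Let $m=\lfloor\sigma R_n\rfloor$, with $\sigma$ small, and $\mu:=\eta'/m$. We construct $(x_i,s_i)$ with $|x_i|\le rR_n$, satisfying~\eqref{c1} and
\begin{equation}\label{gain}
S(x_{i+1},s_{i+1})\ge S(x_i,s_i)+\mu P(x_{i+1}-x_i).
\end{equation}

Assume that the points are constructed up to the index $j\le m$. Then $S(x_j,s_j)\ge M(k)-\eta'-C'\eta'=M(k)-\eta$. So Step~1 applies at $(x_j,s_j)$, and gives~\eqref{c2} there. If $j<m$, Lemma~\ref{lstep} with $R=R_n/2$ provides $(x_{j+1},s_{j+1})$ satisfying~\eqref{c1} and~\eqref{gain}. Since $S$ is bounded, \eqref{gain} forces $d_j=O(\log R_n)$, whence $x_{j+1}\in B_{2rR_n}$. Summing~\eqref{gain} now gives
$$\sum_{i\le j}P(x_{i+1}-x_i)\le2\eta'/\mu=2m.$$
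Thus $\sum_{i\le j}e^{\lambda d_i}\le2(C'+2)m/\e$. If $\sigma$ is small, this implies $|x_{j+1}|\le rR_n$ and closes the induction. The case $j=m-1$ gives both inequalities in~\eqref{c3}.

\emph{Step 3: proof of~\eqref{c4}.} Call a step \emph{long} if $d_i>H$. By~\eqref{c3},
\begin{equation}\label{long}
\sum_{d_i>H}d_i\le C_Je^{-\lambda H/2}m,
\end{equation}
up to increasing $C_J$. The other steps can be grouped into at most $1+C_Jm/H$ runs of consecutive steps, each run having length at most $2H\le H^2$. The function $T_n(x)-\xi\cdot x$ changes by at most $4\kappa$ along a run, and by at most $2Kd_i$ along a long step. This bounds the first term in~\eqref{c4}. The second is then bounded by~\eqref{flat}, since $o(R_n)=o(m)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lslope}}

\subsubsection*{The tangency condition}

We know that $\xi\in\Sigma$, so $\nabla c^*(\xi)\cdot\xi=1$. Suppose that $c_0:=\nabla c^*(\xi)\cdot p-1\ne0$. Then $\tau:=(p-\xi)/c_0-\xi$ is orthogonal to $\nabla c^*(\xi)$. For the corresponding chain, \eqref{c1} and~\eqref{c4} give
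$$\tau\cdot(x_m-x_0)\ge Jm-(1+1/|c_0|)\,C_Jm/H.$$
With $J=C_1+3$ and $H$ large, this contradicts~\eqref{c3}.

Now let $N=2$ and $\xi\ne p$. By the tangency condition, $\xi$ and $\xi-p$ are linearly independent. Suppose that
$$\zeta:=\xi-\vartheta(\xi-p)\notin\Sigma\qquad\text{for some }\vartheta\in(0,1).$$
Take a chain with $\tau=0$ and $J:=KR_\zeta+8\kappa+1$. We choose first $H$ large, and then $n$ large. The constants $C$ depend on neither. Write $T=T_n$, and use the affine coordinates
$$a(x):=\xi\cdot(x-x_0),\qquad b(x):=(\xi-p)\cdot(x-x_0).$$

\subsubsection*{Turning the chain into a graph}

By~\eqref{c1}-\eqref{c2}, $a$ decreases by at least $1$ along every step which is not long. In particular $a(x_m)\le-m/2$, by~\eqref{long}. Discard every point $x_i$, $i\ge1$, with $a(x_i)\ge\min_{j<i}a(x_j)$.

The non-negative quantity $a(x_i)-\min_{j\le i}a(x_j)$ increases only along long steps, and then by at most $Kd_i$. It decreases by at least $1$ along any other step ending at a discarded point. Hence at most $Ce^{-\lambda H/2}m$ points are discarded.

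The remaining points $y_0,y_1,\dots$ are the vertices of a polygonal graph $\Gamma=\{b=\beta(a)\}$, and $|\beta|\le Cm/H$ by~\eqref{c4}. Call an edge of $\Gamma$ \emph{long} if its length exceeds $H$. Such an edge either is a long step, or replaces steps which all have a discarded endpoint. Since $\sum d_i^2\le Cm$, the Cauchy-Schwarz inequality shows that the long edges have total length at most $Ce^{-\lambda H/4}m$.

\subsubsection*{An extremal problem on one side of the graph}

If $c^*(\zeta)>1$, take the upper sign below and set $\chi:=\zeta\cdot(x-x_0)=a-\vartheta b$. If $c^*(\zeta)<1$, take the lower sign and set $\chi:=T$. Let
$$D:=\{-m/2\le a\le0,\ \ \pm\beta(a)\le\pm b\le m\},\qquad F(x):=T(x)-T(x_0)-\zeta\cdot(x-x_0).$$
The set $D$ lies in $B_{CR_n/H}\subset B_{R_n/(2K)}$. So Lemma~\ref{ltouch} applies in $D$, and by~\eqref{flat},
\begin{equation}\label{macro}
F=-(1-\vartheta)b+o(m)\quad\text{in }D.
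\end{equation}

To each long edge, attach the interval of values taken by $\chi$ in its closed $3H$-neighborhood. Let $I_j$ be the components of the union of these intervals. Let $\ell_j$ be the total length of the long edges whose intervals lie in $I_j$. Then $\ell_j\ge H$, $|I_j|\le C\ell_j$ and $\sum\ell_j\le Ce^{-\lambda H/4}m$. The function
$$\psi(r):=H^2\sum_{j:\ r<\min I_j}\ell_j$$
is non-increasing, and $0\le\psi\le m/H$. Define
$$\Phi:=\pm F-\frac{(a+m/4)^2}{KR_\zeta\,m}+\psi(\chi),$$
and pick $x\in D$ with $\Phi(x)>\sup_D\Phi-1/2$. Compare $x$ with the point of $\Gamma$ where $a=-m/4$. By~\eqref{macro} and the bound on $\beta$, we get
$$|a(x)+m/4|+|b(x)|\le Cm/\sqrt H.$$
All the displacements made below have length at most $Cm/\sqrt H$, so they do not reach the three straight sides of $D$. In each of the following cases we find $y\in D$ with $\Phi(y)\ge\Phi(x)+1/2$, which is a contradiction.

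\emph{Case 1: $\dist(x,\Gamma)>R_\zeta$.} Then $B_{R_\zeta}(x)\subset D$. Lemma~\ref{ltouch} gives a point $y$ of this ball with $\pm F(y)\ge\pm F(x)+1$ and $\chi(y)\le\chi(x)$. The quadratic term of $\Phi$ changes by at most $1/2$.

\emph{Case 2: $x$ is within $R_\zeta$ of an edge $[y_i,y_{i+1}]$, but not within $3H$ of any long edge.} Then neither this edge nor the next one is long. Let $e$ be the unit vector with $\xi\cdot e=0$ and $(\xi-p)\cdot e>0$, and set $y:=y_{i+2}\pm H^2e\in D$. By~\eqref{c2},
$$\pm F(y)\ge\pm F(x)+\vartheta H^2(\xi-p)\cdot e-CH,$$
while the quadratic term changes by at most $CH$. It remains to see that $\chi(y)\le\chi(x)$. For the upper sign, this follows from $\chi=a-\vartheta b$. For the lower sign, \eqref{c1}-\eqref{c2} and the choice of $J$ give
$$T(y)\le T(y_{i+1})-J+4\kappa\le T(y_{i+1})-KR_\zeta-4\kappa\le T(x),$$
where the last inequality uses $a(x)\ge a(y_{i+1})-KR_\zeta$.

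\emph{Case 3: $x$ is within $3H$ of a long edge.} Then $\chi(x)$ belongs to the corresponding component $I_j$. It is enough to find $y\in D$ with $\chi(y)<\min I_j$ and $|y-x|\le CH\ell_j$, since then $\Phi(y)-\Phi(x)\ge H^2\ell_j-CH\ell_j\ge1$.

For the upper sign, keep $a$ fixed and increase $b$ by $(|I_j|+1)/\vartheta$. For the lower sign, follow $\Gamma$ from the long edge until the first vertex $y$ with $T(y)<\min I_j$. Each edge on the way starts at a vertex where $T\in I_j$. By~\eqref{c1} there are at most $|I_j|+1$ such edges, and the long ones are counted in $\ell_j$. The length traveled is thus at most $\ell_j+H(|I_j|+1)\le CH\ell_j$.

All cases being impossible, $[p,\xi]\subset\Sigma$.\hfill$\Box$

\subsection{Proof of Lemma~\ref{lsegment}}

If $I$ is a point, use~\eqref{front}. Otherwise write $I=\{\xi_r:=\xi_0+r(\xi_1-\xi_0):0\le r\le1\}$. Each ray from the origin meets $\Sigma$ once, so $a:=\xi_0\cdot x$ and $b:=(\xi_1-\xi_0)\cdot x$ are coordinates. In these coordinates $h_I=a+\max(b,0)$.

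By~\eqref{hull}, $T(x)-T(x')\le h_I(x-x')+C$ for all $x,x'$. The function $\inf_{x'}(T(x')+h_I(x-x'))$ is within $C$ of $T$, and it satisfies the same inequality with $C=0$. Hence
$$T=a+g(b)+O(1),\qquad\text{with $g$ Lipschitz and }0\le g'\le1.$$

\emph{Step 1: contact with a front spreads over a long interval.} Let $Y$ be a compact interval, $d(b):=\dist(b,\partial Y)$, and $r\in[0,1]$. We claim that there is $b_r\in Y$ such that
\begin{equation}\label{contact}
g(b)-rb\ge\max_{b'\in Y}\big(g(b')-rb'\big)-C\qquad\text{for }|b-b_r|\le c\,d(b_r),
\end{equation}
where $c\in(0,1)$ and $C$ do not depend on $Y$ and $r$.

Let $\phi:=\phi_{\xi_r}$ and $G(x,s):=T_v(x,s)-T_\phi(x,s)=g(b)-rb+O(1)$. Let $\sigma$ be the supremum of $G$ over the strip $\{b\in Y\}$ and over all levels. Choose $(x_*,s_*)$ in the strip with $G(x_*,s_*)\ge\sigma-e^{-|Y|}$. Set $b_r:=b(x_*)$, $d:=d(b_r)$ and $t_*:=T_v(x_*,s_*)$. Then $t_*=\sigma+\xi_r\cdot x_*+O(1)$. Since $g$ is Lipschitz, only large values of $d$ need a proof.

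Let $w:=\phi(\cdot-\sigma,\cdot)-v$ and $E:=e^{\lambda(t-\sigma-\xi_r\cdot x+|x-x_*|)}$. One has $w\le C_0e^{-\lambda|x-x_*|}E$ everywhere. By~\eqref{active}, all the active points lie outside the strip. Lemma~\ref{lmp}(a) therefore gives $w\le Ce^{-\lambda d/|\xi_1-\xi_0|}E$. For some fixed $c_1\in(0,1)$, it follows that
$$w\le Ce^{-c_1d}\ \text{ in }\{|t-t_*|+|x-x_*|\le c_1d\},\qquad w(t_*,x_*)\ge-Ce^{-d}.$$
In this region, $Ce^{-c_1d}-w$ is a non-negative solution of a linear equation with bounded coefficients and a source of size $O(e^{-c_1d})$. Apply the Harnack inequality $j:=\lfloor c_2d\rfloor$ times, in unit time steps, with $c_2>0$ small. This yields
$$|w(t_*-j,x)|\le C^{j+1}e^{-c_1d}\le Ce^{-c_1d/2}\quad\text{if }\xi_r\cdot(x-x_*)=-j\text{ and }|b(x)-b_r|\le j.$$
At these points, $\phi(t_*-j-\sigma,x)$ is bounded away from $0$ and $1$. For $d$ large, so is $v(t_*-j,x)$. Thus $T(x)=t_*-j+O(1)$, that is, $g(b)-rb=\sigma+O(1)$. This proves~\eqref{contact}.

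\emph{Step 2: second differences of $g$.} Let $\bar g$ be the concave envelope of $g$ on $Y$. Its slopes lie in $[0,1]$. Fix an interior point $b_0$ of $Y$, and set $d_0:=d(b_0)$. Let $r$ be a supergradient of $\bar g$ at a point $b'$ with $|b'-b_0|\le d_0/2$.

The set where $\bar g(b)-rb$ is within $C$ of its maximum is an interval. It contains $b'$ and the interval in~\eqref{contact}. As $d_0/2\le|b'-b_r|+d(b_r)$, its length is at least $c'd_0$, for a fixed $c'\in(0,1/2]$. So it contains an interval $Y_r\subset[b_0-d_0,b_0+d_0]$ of length $c'd_0$.

For two such slopes $r,r'$, the function $(r-r')b$ oscillates by at most $2C$ on $Y_r\cap Y_{r'}$. If $|r-r'|\ge4C/(c'd_0)$, the centers of $Y_r$ and $Y_{r'}$ are thus at least $c'd_0/2$ apart. Only a bounded number of slopes can be separated in this way. Hence the supergradients of $\bar g$ in $[b_0-d_0/2,b_0+d_0/2]$ form an interval of length at most $C/d_0$.

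Summing over dyadic values of $d_0$, the slope $\bar g'(b)$ differs from a slope at the midpoint of $Y$ by at most $\min(1,C/d(b))$. Now integrate, and recall that $\bar g\ge g$, with equality on $\partial Y$. This bounds $2g(b)-g(b+\ell)-g(b-\ell)$ from above by $C\log(2+|\ell|)$.

Step~1 also holds for minima, with $\sigma=\inf G$, $w=v-\phi(\cdot-\sigma,\cdot)$ and $E=e^{\lambda(t-T(x)+|x-x_*|)}$. Using the convex envelope, we conclude that
$$|g(b+\ell)+g(b-\ell)-2g(b)|\le C\log(2+|\ell|)\qquad\text{for all }b,\ell\in\R.$$

\emph{Step 3: conclusion.} By this estimate, $2^{-j}(g(b+2^j\ell)-g(b))$ converges as $j\to+\infty$, uniformly in $b$. The limit does not depend on $b$, because $g$ is Lipschitz. So, for each $k\in\Z^2$, $2^{-j}S^v_{2^jk}$ converges uniformly to a constant $\sigma_k$, and $\sigma_{-k}=-\sigma_k$.

Apply~\eqref{smp} to a limit of translates of $v$ along a maximizing sequence of $S_k^v$. This shows that $\sup S^v_{2^jk}\ge2^j\sup S^v_k$. Hence $S_k^v\le\sigma_k$, and using $-k$ we get $S_k^v\equiv\sigma_k$. The map $k\mapsto\sigma_k$ is then additive, so $\sigma_k=\xi\cdot k$ for some $\xi$. By~\eqref{hull}, $\xi\in I$, and~\eqref{front} ends the proof.\hfill$\Box$

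\subsection{Proofs of Theorem~\ref{th1} and Corollaries~\ref{cor1}-\ref{cor2}}

Let $u$ be uniformly invading, with $T$ given by Proposition~\ref{pwidth}. We use the following observation twice. Suppose that $\rho_n\to+\infty$, and that $(T(y_n+\rho_n\cdot)-T(y_n))/\rho_n$ converges locally uniformly to a function which is differentiable at $z$, with gradient $p$. Let $k_n\in\Z^N$ satisfy $(k_n-y_n)/\rho_n\to z$ and $\liminf T(k_n)/\rho_n>0$. Then Theorem~\ref{th2} applies to
\begin{equation}\label{trans}
u_n:=u(T(k_n)+\cdot,k_n+\cdot),\qquad T_n:=T(k_n+\cdot)-T(k_n),
\end{equation}
with $R_n=r_n\rho_n$, provided $r_n\to0$ slowly enough. By~\eqref{class}, the resulting convergence to a front is uniform in time.

\begin{proof}[Proof of Theorem~\ref{th1}]
We claim that there is an integer $n\ge2$ with the following property. Whenever a cube of side at least $n^2$, disjoint from $\supp u_0$, is divided into $n^N$ equal subcubes, one of these consists of $\e$-planar points.

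Otherwise, for each $n$ there is a counterexample $y_n+[0,\rho_n]^N$. Along a subsequence, the rescaled arrival times converge to a Lipschitz function. It is differentiable at some $z\in(0,1)^N$, by Rademacher's theorem. The subcube containing $y_n+\rho_nz$ has a point $x_n$ which is not $\e$-planar. Let $k_n$ be a nearest lattice point. Then $\liminf T(k_n)/\rho_n>0$ by Proposition~\ref{pwidth}. By the observation, infinitely many of the $x_n$ are $\e$-planar, a contradiction.

Iterating the claim $j$ times, the points which are not $\e$-planar are covered by $(n^N-1)^j$ cubes of side $R/n^j$. We stop as soon as this side is less than $n^2$. The theorem follows, with $\gamma$ defined by $n^{N-\gamma}=n^N-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
After a time shift, $T(0)=0$. By Lemma~\ref{lentire}(a), Theorem~\ref{th2} applies to the constant sequence $(u,T)$. So $u$ is a time shift of some $\phi_\xi$. Then $T(x)-\xi\cdot x$ is bounded, whence $\xi=p$.
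\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
By~\cite[Proposition~2.6]{GHR1}, $\W$ is a star-shaped neighborhood of $0$, with $rz'\in\W$ for $0\le r<1$ and $rz'\notin\overline\W$ for $r>1$, whenever $z'\in\partial\W$. Together with~\eqref{class}, this shows that $T(R\,\cdot)/R$ converges locally uniformly, as $R\to+\infty$, to the gauge $\overline T(x):=\inf\{t>0:x/t\in\W\}$. This Lipschitz function is differentiable at $z$, with $\overline T(z)=1$ and $\nabla\overline T(z)=p$.

Taking $k_n$ nearest to $nz$ in~\eqref{trans} gives $p\in\Sigma$. If $I(p)=\{p\}$, it also shows that all the functions $\phi_p(t,\cdot+y)$ belong to $\Omega_{z/|z|}(u)$. So do $0$ and $1$, by taking the times $T(k_n)/2$ and $2T(k_n)$.

Conversely, let $t_n\to+\infty$ and $x_n/|x_n|\to z/|z|$, and let $u(t_n,x_n+\cdot)$ converge to a limit other than $0$ and $1$. By~\eqref{class}, $t_n-T(x_n)$ is bounded. Hence $|x_n|\to+\infty$ and $x_n/t_n\to z$. The observation, with $y_n=0$, $\rho_n=t_n$ and $k_n$ nearest to $x_n$, gives~\eqref{omega}.

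If $u_0$ is compactly supported, then $\W=\W_0$. The function $c^*(\xi)-z\cdot\xi$ is non-negative and vanishes at $p$, so $\nabla c^*(p)=z$. Any $\xi\in I(p)$ lies in the tangent hyperplane at $p$, that is, $z\cdot\xi=1$. Such a $\xi$ is an outer normal to $\W_0$ at $z$, hence $\xi=p$. The last assertion follows, since every direction is normal to $\partial\W_0$ at some point.
\end{proof}

\section{Proofs of the other results}\label{s4}

Nothing in this section relies on Sections~3.1-3.5.

\subsection{The auxiliary lemmata}\label{s41}

\begin{proof}[Proof of Lemma~\ref{lmp}]
We use the harmonic coordinates of periodic homogenization. Since $q$ has zero divergence and zero mean, the Fredholm alternative gives $X\in C^{2,\alpha}(\R^N;\R^N)$, locally, with $X(x)-x$ periodic and $LX_i=0$. Let $g_r$ be a mollification of $g$ at the scale $r$, and let $\tilde g:=g_r\circ X$. Then
$$L\tilde g=\sum_{i,j}(\partial_{ij}g_r)(X)\,A\nabla X_i\cdot\nabla X_j=O(1/r).$$
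Fix $r$, depending only on $K$ and $L$, such that $|L\tilde g|\le1/4$. Both $\tilde g-g$ and $\nabla\tilde g$ are bounded. For $\lambda$ small, $\Psi:=e^{\lambda(t-\tilde g)}$ is thus comparable to $E$ and satisfies
$$\partial_t\Psi-L\Psi=\lambda\big(1+L\tilde g-\lambda A\nabla\tilde g\cdot\nabla\tilde g\big)\Psi\ge\tfrac\lambda2\Psi.$$
In case (a), for $C$ large, the positive part of $w-C(\mu_0+\mu_1e^{-\lambda(t-t_1)/2})\Psi$ is a subsolution for $\partial_t-L$. It has zero initial trace and at most exponential growth, so it vanishes. In case (b), compare $w$ with $C\mu_1e^{\Lambda(t-t_1)}\Psi$.
\end{proof}

Next we record a form of the sliding method of~\cite{BH1,BH2}. Let $v_1$ be a subsolution and $v_2$ a supersolution in $\{t\le t_2\}$, with values in $[0,1]$ and uniform parabolic estimates. Assume that $v_1\to0$ uniformly as $t-g(x)\to-\infty$, for some Lipschitz function $g$. Then
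\begin{equation}\label{comp}
(v_1,v_2)\text{ has no active point}\quad\Longrightarrow\quad v_1\le v_2.
\end{equation}
Indeed, for each $\e>0$ the function $v_1-v_2-\e$ lies below a multiple of $E$, and Lemma~\ref{lmp}(a) applies with $\mu_0=0$.

Now let one of the two functions be entire, and shift it in time. The shifts for which $v_1\le v_2$ form a closed set. If $\sigma$ is a boundary point of this set, then by~\eqref{comp} there are active points for shifts tending to $\sigma$. Translate these points to $\{0\}\times[0,1]^N$ and pass to the limit. The two limit functions are ordered, and they touch at a value in $[\delta,1-\delta]$. By the strong maximum principle, \emph{they coincide for $t\le0$}.

\begin{proof}[Proof of Lemma~\ref{lentire}]
For (a), let $u<\delta$ for $t\le T-\kappa$. Apply Lemma~\ref{lmp}(a) to $u-\e$, with $g=T$ and $\mu_0=e^{\lambda\kappa}$, and let $\e\to0$. Part (b) is a case of~\eqref{comp}.

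For (c), \eqref{comp} gives $u\le u(\cdot+\sigma,\cdot)$ for $\sigma\ge2\kappa$. A positive boundary point of the set of such shifts would produce an element of $\F(\infty)$ which is time-periodic for $t\le0$, contrary to~\eqref{class}. Thus $\partial_tu\ge0$. The strong maximum principle makes the inequality strict.
\end{proof}

The following lemma is a variant of arguments in~\cite{R1,GHR1}.

\begin{lemma}\label{lhalf}
Let $0\le v\le1$ be an entire solution and $p\in\R^N$.
\begin{enumerate}
\item[(i)] If $v\not\equiv1$ and $v\to1$ uniformly as $t-p\cdot x\to+\infty$ with $t\le0$, then $c^*(p)\le1$.
\item[(ii)] If $v\not\equiv0$ and $v\to0$ uniformly as $t-\min(p\cdot x,0)\to-\infty$, then $c^*(p)\ge1$. If moreover $c^*(p)=1$, then $\sup v=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\ne0$, let $c:=c^*(p)$ and $\psi(t,x):=\phi_{p/c}(t/c,x)$. This function tends to $0$ and $1$ as $t-p\cdot x\to-\infty$ and $+\infty$. It is a strict subsolution if $c>1$, and a strict supersolution if $c<1$. Any limit of its translates, other than $0$ and $1$, is a time shift of $\psi$.

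(i) Suppose that $c>1$. For very negative $\sigma$, \eqref{comp} gives $\psi(\cdot+\sigma,\cdot)\le v$ in $\{t\le0\}$. The set of such $\sigma$ has no boundary point, because a strict subsolution cannot coincide with a solution. So it is $\R$, and $v\equiv1$.

(ii) Suppose that $c^*(p)\le1$. Choose $t_2$ such that $v\le\delta$ when $t-\min(p\cdot x,0)\le t_2$, and work in $\{t\le t_2\}$. If $p=0$, then~\eqref{comp} with $v_2=0$ gives $v\equiv0$. So $p\ne0$. By~\eqref{comp}, $v\le\psi(\cdot+\sigma,\cdot)$ for large $\sigma$. Since $v\not\equiv0$, the set of such $\sigma$ has a boundary point. A limit of translates of $v$ thus coincides, for $t\le0$, with a time shift of $\psi$. Hence $c=1$ and $\sup v=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ltouch}]
Otherwise, translating counterexamples with $R_\zeta\to+\infty$, we get $(v,T)\in\F(\infty)$ and $\bar x$ with $T(\bar x)=0$ and the following properties. If $c^*(\zeta)>1$, then $T(y)\le\zeta\cdot(y-\bar x)+1$ whenever $\zeta\cdot(y-\bar x)\le0$. This contradicts Lemma~\ref{lhalf}(i). If $c^*(\zeta)<1$, then $T(y)\ge\min(0,\zeta\cdot(y-\bar x)-1)$ for all $y$. This contradicts Lemma~\ref{lhalf}(ii).
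\end{proof}

\subsection{Proof of Proposition~\ref{pwidth}}

Let $U:=\supp u_0$. By the Harnack inequality for $1-u$, one has $u(t,\cdot)\ge\theta$ in $U+B_{\rho+\sqrt N}$ for large $t$. For $k\in\Z^N$, set
$$T(k):=\min\{t\ge1:u(t,\cdot)\ge\theta\text{ in }B_\rho(k)\}.$$
By~\eqref{inv}, periodicity and comparison, $T$ is finite and Lipschitz on $\Z^N$. Extend it to a $K$-Lipschitz function $T\ge1$ on $\R^N$. It is bounded on $U$, and the same comparison gives the lower bound in~\eqref{class}.

Lemma~\ref{lmp}(b), with $g=\dist(\cdot,U)$, shows that
\begin{equation}\label{finite}
u(t,x)>\delta\quad\Longrightarrow\quad\dist(x,U)\le C(1+t)\ \text{ and }\ T(x)\le C(1+t).
\end{equation}
In particular $T\ge c\dist(\cdot,U)-C$. Also, Lemma~\ref{lmp}(a) with $\mu_0=\mu_1=1$ shows that, for any $K$-Lipschitz function $g$,
\begin{equation}\label{ahead}
g\le0\text{ on }U,\quad u\le\delta\text{ in }\{0<t<g(x)\}\quad\Longrightarrow\quad u\le Ce^{\lambda(t-g(x))}.
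\end{equation}
It is therefore enough to prove that $T(x)-t$ is bounded above on $\{u>\delta\}$.

Suppose that it is not. We use a sup-convolution, as in the theory of viscosity solutions~\cite{CIL}. The function
$$T^n(y):=\max_x\Big(T(x)-\frac{|x-y|^2}{2n}\Big)$$
is $K$-Lipschitz, and $T\le T^n\le T+K^2n/2$. Let $h_n(r):=\beta_n^{-1}\log(1+\beta_nr)$, with $0<\beta_n\le1/n$, and
$$D_n:=\sup\{h_n(T^n(y))-t:u(t,y)>\delta\}.$$
This is finite by~\eqref{finite}, and $D_n\ge n^2$ if $\beta_n$ is small enough. For large $n$, \eqref{ahead} applies to $g_n:=h_n(T^n)-D_n$.

Choose $(t_n,y_n)$ with $u(t_n,y_n)>\delta$ and $t_n\le g_n(y_n)+1$. Then
\begin{equation}\label{gap}
T(y_n)-t_n\ge n^2-K^2n/2-1\to+\infty,
\end{equation}
and $t_n\to+\infty$ by~\eqref{finite}. Let $x_n$ realize the maximum defining $T^n(y_n)$, and let $p_n:=(x_n-y_n)/n$. Then $|p_n|\le K$, $T(x_n)\to+\infty$, and
$$T(x_n+x)\le T(x_n)+p_n\cdot x+\frac{|x|^2}{2n},\qquad T^n(y_n+x)\ge T^n(y_n)+p_n\cdot x-\frac{|x|^2}{2n}.$$
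We may assume that $p_n\to p$ and $h_n'(T^n(y_n))\to\vartheta\in[0,1]$. Let $k_n$ and $l_n$ be lattice points nearest to $x_n$ and $y_n$.

A limit $v$ of $u(T(k_n)+\cdot,k_n+\cdot)$ satisfies $v\ge1-\omega(t-p\cdot x-C)$. By the minimality of $T(k_n)$, $v\not\equiv1$. Lemma~\ref{lhalf}(i) gives $c^*(p)\le1$.

A limit $\tilde v$ of $u(t_n+\cdot,l_n+\cdot)$ is not identically $0$. It satisfies $\tilde v\le Ce^{\lambda(t-\vartheta p\cdot x)}$, by~\eqref{ahead} and $|h_n''|\le1/n$. Since $c^*(\vartheta p)\le1$, Lemma~\ref{lhalf}(ii) gives $\sup\tilde v=1$. By the Harnack inequality, $\tilde v(t,\cdot)>\theta$ in $\overline{B_\rho(k)}$ for some $t\in\R$ and $k\in\Z^N$. Then $T(l_n+k)\le t_n+t$ for large $n$, contradicting~\eqref{gap}.\hfill$\Box$

\subsection{Proof of Proposition~\ref{pdiff}}

By Lemma~\ref{lentire}(a) and the continuity of the profiles, all the fronts belong to one class $\F(\infty)$. Fix $p\in\Sigma$ and set
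$$\phi:=\phi_p,\qquad E:=e^{\lambda(t-p\cdot x+|x|)},\qquad Z:=\{|t-p\cdot x|\le\kappa+1\}.$$
Parabolic estimates give $\partial_t\phi\le CE$. Let $\mathcal T$ be the vector space of those $\tau\in\R^N$ for which~\eqref{lin}-\eqref{corr} has a solution.

\emph{Step 1: $p\notin\mathcal T$, and the solutions with $\tau=0$ are multiples of $\partial_t\phi$.} Let $w$ be a solution with $\tau=\gamma p$, where $\gamma\in\{0,1\}$. The function $w/\partial_t\phi-\gamma t$ is invariant under the translations $(p\cdot k,k)$. So it reaches its maximum over $Z$ at some $(t_0,x_0)$. Choose $c$ such that $W:=w-c\,\partial_t\phi$ vanishes there. Then $W\le0$ in $Z\cap\{t\le t_0\}$, while $\partial_sf(x,\phi)\le0$ outside $Z$. By Lemma~\ref{lmp}(a), $W\le0$ for $t\le t_0$. The strong maximum principle and uniqueness give $W\equiv0$, which forces $\gamma=0$.

\emph{Step 2: limits of secants belong to $\mathcal T$.} Let $p_n\in\Sigma\setminus\{p\}$, with $\e_n:=|p_n-p|\to0$ and $(p_n-p)/\e_n\to\tau$. Set
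$$w_n:=\phi-\phi_{p_n},\qquad\mu_n:=\e_n+\max_{Z\cap\{x\in[0,1]^N\}}|w_n|.$$
For $k\in\Z^N$,
\begin{equation}\label{cocycle}
w_n(t+p\cdot k,x+k)=w_n(t,x)+\phi_{p_n}(t,x)-\phi_{p_n}(t-(p_n-p)\cdot k,x).
\end{equation}
Hence $|w_n|\le C\mu_n(1+|x|)\le C\mu_nE$ in $Z$. For large $n$, \eqref{class} gives $|w_n|\le C_0e^{-\lambda|x|/2}E$ everywhere. Outside $Z$, an active point for either ordering of $\phi$ and $\phi_{p_n}$ satisfies $|x|\ge1/\e_n$, so that $|w_n|\le C\e_nE$ there. Lemma~\ref{lmp}(a) yields $|w_n|\le C\mu_nE$ everywhere.

A limit $w$ of $w_n/\mu_n$ solves~\eqref{lin} and vanishes at $(0,0)$. By~\eqref{cocycle}, it satisfies~\eqref{corr} with $\gamma\tau$ in place of $\tau$, where $\gamma:=\lim\e_n/\mu_n$. If $\gamma=0$, then $w\not\equiv0$ by the definition of $\mu_n$, and this contradicts Step~1 since $\partial_t\phi(0,0)>0$. So $\gamma>0$ and $\tau\in\mathcal T$.

\emph{Step 3: conclusion.} As $\Sigma$ is a continuous radial graph, every two-dimensional subspace containing $p$ contains a limit of unit secants at $p$. By Steps~1-2, $\mathcal T$ is a hyperplane which does not contain $p$, and $p+\mathcal T$ is tangent to $\Sigma$ at $p$. By homogeneity, $c^*$ is differentiable at $p$, and $\mathcal T=\nabla c^*(p)^\perp$.\hfill$\Box$

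\end{document}
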